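\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{art}[thm]{}
\numberwithin{equation}{thm}

\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\an{{\rm an}}
\def\val{{\rm val}}
\def\vol{{\rm vol}}
\def\Res{{\rm Res}}
\def\dv{{\rm div}}
\newcommand{\Aan}{A^{\rm an}}
\newcommand{\Vcal}{{\mathscr V}}
\newcommand{\Hcal}{{\mathscr H}}
\newcommand{\Pcal}{{\mathscr P}}
\newcommand{\ve}{\varepsilon}
\newcommand{\metr}{{\|\hspace{1ex}\|}}

\title[Small subvarieties and canonical currents]
{Equidistribution of small subvarieties as currents on Berkovich spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

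\begin{document}

\begin{abstract}
We show that subvarieties of small N\'eron--Tate height in an abelian variety over a number field equidistribute as currents at every finite place. The limit depends only on their numerical class. For a product of divisor classes, it is the product of the canonical Chern $\delta$-forms. Earlier equidistribution theorems describe only the canonical measures of the subvarieties. As applications, truncated local intersection numbers with a fixed cycle are negligible, and the normalized heights converge for arbitrary integrable metrics on symmetric line bundles. The proof transfers positivity from an archimedean place to the finite places, and the statement fails over function fields.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\setcounter{section}{-1}
\tableofcontents

\section{Introduction}

Equidistribution is one of the main arithmetic reasons for doing analysis on Berkovich spaces. Szpiro, Ullmo and Zhang \cite{SUZ} proved that Galois orbits of small points on an abelian variety equidistribute at archimedean places. Chambert-Loir \cite{CL}, Gubler \cite{Gu1} and Yuan \cite{Yu} obtained non-archimedean versions. For small subvarieties $Y$ of dimension $p$, Baker and Ih \cite{BI}, Autissier \cite{Au} and Yuan \cite{Yu} showed that the \emph{measures} $c_1(\overline L)^p\wedge\delta_Y$ equidistribute. See Gualdi and Mart\'inez \cite{GM} for more general heights.

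Chambert-Loir and Ducros \cite{CLD} then attached a \emph{current} $\delta_Y$ to $Y$ at each finite place. Gubler and K\"unnemann \cite{GK1,GK2} showed that canonical metrics have Chern $\delta$-forms and established their positivity properties. This provides candidates for the limits of the currents $\delta_Y$. The current contains much more information than the measure. At a place of good reduction, the measure sees only the generic points of the reduction of $Y$, while the current also sees how $Y$ meets a given subscheme modulo powers of the prime. In this paper, we prove equidistribution of the currents.

Let $A$ be an abelian variety of dimension $n$ over a number field $F$, with an ample symmetric line bundle $L$, and let $0<p<n$. A sequence $(Y_k)$ of $p$-dimensional subvarieties of $A$ is \emph{small} if the normalized N\'eron--Tate heights $\hat h(Y_k)$ tend to zero. It is \emph{strict} if no proper torsion coset of $A_{\overline F}$ contains a geometric component of $Y_k$ for infinitely many $k$.

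Fix a finite place $v$ and let $\Aan$ be the analytification over $K=\C_v$. A \emph{test form} is a finite sum of expressions
\[
f\,c_1(\overline M_1)\wedge\dots\wedge c_1(\overline M_p),
\]
where $f$ is continuous on $\Aan$ and each $\overline M_i$ is a quotient of line bundles with semipositive approximable metrics. This covers Chern $\delta$-forms of formal and of canonical metrics. By Lemma \ref{smooth}, it also covers all smooth $(p,p)$-forms. To a numerical class $\alpha$ of $p$-cycles, we associate a \emph{canonical current} $\omega_\alpha$ by averaging a representative over the skeleton of $\Aan$. If $\alpha=c_1(L_1)\cdots c_1(L_{n-p})$, then
\[
\omega_\alpha=c_1(L_1,\metr_{\rm can})\wedge\dots\wedge c_1(L_{n-p},\metr_{\rm can}).
\]

\begin{thm}\label{main}
Let $(Y_k)$ be a small strict sequence of $p$-dimensional subvarieties of $A$ and let $v$ be any finite place. For every test form $\eta$ on $\Aan$, we have
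\[
\lim_{k\to\infty}\frac1{\deg Y_k}\Bigl(\int_{Y_k}\eta-\langle\omega_{[Y_k]},\eta\rangle\Bigr)=0.
\]
In particular, if $[Y_k]/\deg Y_k$ converges to $\alpha$, then $\delta_{Y_k}/\deg Y_k$ converges to $\omega_\alpha$ as a current in the sense of Chambert-Loir and Ducros.
\end{thm}

If the numerical classes of $p$-cycles have rank one, then the limit is always $c_1(L,\metr_{\rm can})^{n-p}/\deg A$. Theorem \ref{main} also determines the asymptotics of non-canonical heights, such as the Faltings height of $Y_k$ in a projective embedding given by a power of $L$.

\begin{cor}\label{heights}
Let $(Y_k)$ be small and strict with $[Y_k]/\deg Y_k\to\alpha$. Let $\overline M_0,\dots,\overline M_p$ be symmetric line bundles on $A$ with arbitrary integrable adelic metrics. Then $(\overline M_0\cdots\overline M_p\cdot Y_k)/\deg Y_k$ converges, and the limit depends on the sequence only through $\alpha$.
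\end{cor}

In Section \ref{local}, we study the local height of a translate $Y+g$ as a function of $g\in\Aan$. This follows the spirit of the super-potentials of Dinh and Sibony \cite{DS}. We have to show that this function becomes constant on the skeleton, and that it does not drop between the skeleton and the origin.

Section \ref{fourier} treats the skeleton. We apply equidistribution of measures to the Poincar\'e bundle on $Y_k\times Y_k$ and obtain the squared norm of a Fourier coefficient of $Y_k$. Related uses of self-products appear in the proof of the Bogomolov conjecture \cite{Zh2} and in Zhang's work on the $\varphi$-invariant \cite{Zh3}.

The second problem is the main one. Let $Z$ be an effective cycle of dimension $n-p-1$ on $A_K$ and let $\rho<1$. If $A$ has good reduction at $v$, let $i_\rho(Y,Z)$ be the minimum of the local intersection numbers of $Y+a$ and $Z$, where $a\in A(K)$ has distance at most $\rho$ from the origin. The general definition is \eqref{irho}.

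\begin{thm}\label{trunc}
If $(Y_k)$ is small and strict, then $i_\rho(Y_k,Z)=o(\deg Y_k)$.
\end{thm}

This is a statement of Bogomolov type. It says that the subvarieties with $i_\rho(Y,Z)\ge\ve\deg Y$ have height bounded away from zero, unless they lie in a fixed finite union of proper torsion cosets.

In Section \ref{global}, we use positivity of currents at an archimedean place to bound the $v$-adic energy of a metric on $Y_k$ by its energy on $A$. The link between the two places is the filtration by minima of Boucksom and Chen \cite{BC}. In Section \ref{tubes}, we apply this bound to a metric with a singularity of multiplicity $1/\ell$ along $Z$. It detects $i_\rho$ at order $\ell^{-p-1}$, while its energy on $A$ has order $\ell^{-p-2}$. For points and divisors, a comparable perturbation was used by Chambert-Loir and Thuillier \cite{CLT}. Section \ref{proofs} proves Theorem \ref{main} and shows that it fails over function fields. We do not obtain a rate of convergence.

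One input is recent. Lemma \ref{hodge} uses the Hodge standard conjecture for the abelian part of the reduction at $v$. By Milne \cite{Mi}, this follows from the Hodge conjecture for CM abelian varieties, which is proved in the preprint \cite{OAI}. That preprint is not used for Theorem \ref{trunc}. It is not needed for Theorem \ref{main} if $A$ has potentially good reduction at $v$, if $p=1$, or if the abelian part has dimension at most four. These cases include all places when $n\le5$.

\subsection{Terminology}
Subvarieties are closed and integral over the given field. A subvariety over $F$ is thus a Galois orbit, and we regard it as a cycle on $A_K$. Degrees are taken with respect to $L$. Heights are absolute, and $\hat h(Y)=\overline L^{p+1}\cdot Y/((p+1)\deg Y)$. We write $N_p$ for the real vector space of $p$-cycles modulo numerical equivalence.

Line bundles on abelian varieties are rigidified and carry their canonical metrics unless we say otherwise. A continuous function $u$ is called \emph{$M$-psh} if the metric $e^{-u}\metr$ on $M$ is semipositive approximable in the sense of \cite[\S7]{GK2}. For $g\in\Aan$, the translate $Y+g$ is a cycle over the completed residue field of $g$. The letter $C$ denotes positive constants independent of $Y$ and $k$.

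\section{Local heights of translates}\label{local}

In this section, we work over $K$.

\begin{art}\label{raynaud}
The space $\Aan$ is the quotient of a Raynaud extension of an abelian variety $B$ of good reduction by a torus with cocharacter lattice $N$. There is a canonical map $\val:\Aan\to\Sigma=N_\R/\Lambda$ to a real torus. Its fibre over $x$ has a unique Shilov point $\xi_x$, and $x\mapsto\xi_x$ identifies $\Sigma$ with the skeleton. We have $c_1(\overline L)^n=\deg(A)\,\mu$ for the Haar probability measure $\mu$ on $\Sigma$ \cite{Gu2}.

A line bundle $M$ determines a symmetric bilinear form $b_M$ on $N_\R$ and a divisor class $\Hcal_M$ on the reduction $\tilde B$. By \cite[Example 8.10]{GK2}, the canonical $\delta$-form $c_1(\overline M)$ depends only on the numerical class of $M$. In particular, it is translation invariant.

The formal fibre of the origin is an open unit polydisc with a group law over $K^\circ$. For $\rho\in|K^\times|$ with $\rho<1$, let $G_\rho$ and $G_\rho^-$ be its closed and open polydiscs of radius $\rho$. Let $\gamma_\rho$ be the Gauss point of $G_\rho$. An effective divisor $D$ has a N\'eron function $\varphi_D=\log\|s_D\|$, defined up to a constant.
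\end{art}

\begin{lem}\label{neron}
We have $\varphi_D(0)\le\varphi_D(\gamma_\rho)\le\varphi_D(\xi_0)$. The restriction of $\varphi_D$ to $\Sigma$ is Lipschitz with constant $C\deg D$.
\end{lem}

\begin{proof}
On $\val^{-1}(0)$, the metric comes from a formal model with integral special fibre. On $G_\rho$, it has a frame of constant norm. So the inequalities follow from the maximum principle.

The Fourier expansion of $s_D$ shows that $\varphi_D(\xi_x)+b_D(x,x)/2$ is a supremum of affine functions on $N_\R$ \cite{FRSS}. Since $C\deg(D)L-D$ is ample, we have $b_D\le C\deg(D)b_L$. A periodic function which becomes convex after adding $c\,b_L(x,x)$ is Lipschitz with constant $O(c)$.
\end{proof}

\begin{art}\label{energy}
Let $M_0,\dots,M_p$ be ample and symmetric, and let $u_i$ be $M_i$-psh. Write $\omega_i=c_1(\overline M_i)$ and $\theta_i=\omega_i+d'd''u_i$. The \emph{local height} of a $p$-cycle $Y$ is
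\[
E_Y(u_0,\dots,u_p)=\sum_{i=0}^p\int_Yu_i\,\theta_0\wedge\dots\wedge\theta_{i-1}\wedge\omega_{i+1}\wedge\dots\wedge\omega_p .
\]
It is symmetric in the pairs $(M_i,u_i)$, and
\begin{equation}\label{change}
E_Y(u_0,u_1,\dots)-E_Y(u_0',u_1,\dots)=\int_Y(u_0-u_0')\,\theta_1\wedge\dots\wedge\theta_p .
\end{equation}
For effective $Y$, it is therefore Lipschitz in the $u_i$ with constant $C\deg Y$. If all pairs equal $(M,u)$, we write $E_Y(u)$. We define $E_A(u)$ in the same way.

For a bounded $K^\circ$-submodule $\Vcal$ of $H^0(A_K,M)$, put $u_\Vcal=\sup_{s\in\Vcal}\log\|s\|$. If $\Vcal$ is finitely generated and has no base points, then $e^{-u_\Vcal}\metr$ is the pull-back of the standard formal metric on a projective space. We then call $u_\Vcal$ a \emph{Fubini--Study function}. For ample $M$, every $M$-psh function is a uniform limit of functions $\frac1mu_\Vcal$ with $u_\Vcal$ Fubini--Study for $M^m$. Differences of these functions are dense among all continuous functions \cite{BE}.

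Consequently, every test form $\eta$ can be approximated by a linear combination $\eta'$ of integrands as in \eqref{change} with Fubini--Study data, in the sense that $|\int_Y(\eta-\eta')|\le\ve\deg Y$ for all effective $Y$ over all extensions of $K$. One first approximates $f$, and then the metrics.
\end{art}

\begin{art}\label{general}
A property holds for \emph{general} $s$ in a finitely generated module $\Vcal$ if it holds whenever the reduction of $s$ avoids some proper Zariski closed subset of $\Vcal\otimes\tilde K$. Let $\theta$ be the curvature of a Fubini--Study metric given by $\Vcal$ on a projective variety $X$, and let $\eta$ be a test form of complementary degree. Given $\ve>0$, a general $s\in\Vcal$ satisfies
\[
\Bigl|\int_X\eta\wedge\theta-\int_{\dv(s)}\eta\Bigr|<\ve .
\]
Indeed, if $\eta$ is defined on a model, then equality of the integrals holds as soon as $\dv(s)$ has no vertical component. The approximation in \ref{energy} gives the general case.
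\end{art}

For cycles $Z$ and $Y$, let $Z\ominus Y$ be the push-forward of $Z\times Y$ under $(z,y)\mapsto z-y$.

\begin{prop}\label{res}
Let $M_0,\dots,M_p$ be very ample and symmetric, and let $Y$ be an effective $p$-cycle. There are a line bundle $Q$ on $A_K$, metrized by a constant multiple of its canonical metric, and a polynomial map $\Res_Y:\prod_iH^0(M_i)\to H^0(Q)$ with the following properties.
\begin{itemize}
\item[(a)] If the divisors of $s=(s_0,\dots,s_p)$ meet properly in a cycle $Z$, then $\dv\,\Res_Y(s)=Z\ominus Y$.
\item[(b)] If no $\Vcal_i\subset H^0(M_i)$ has a base point on $Y+g$, then
\[
E_{Y+g}(u_{\Vcal_0},\dots,u_{\Vcal_p})=\sup_{s\in\prod\Vcal_i}\log\|\Res_Y(s)(g)\|.
\]
For finitely generated $\Vcal_i$, a general $s$ attains the supremum.
\end{itemize}
\end{prop}

\begin{proof}
We may assume $Y$ integral. Let $a:Y\times A\to A$ be the addition. We take for $Q$ the metrized Deligne pairing of the $a^*\overline M_i$ along the second projection, and $\Res_Y(s)=\langle a^*s_0,\dots,a^*s_p\rangle$. The metric is continuous and compatible with base change (see \cite[\S8]{BE} and \cite[Ch.~4]{YZ}). Property (a) is the formula for the divisor of such a section.

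We have $a^*\overline M_i=p_1^*\overline M_i\otimes\overline P_i\otimes p_2^*\overline M_i$, and pull-back by ${\rm id}\times[2]$ raises the three factors isometrically to the powers $1$, $2$ and $4$. Hence $Q$ is the product of a constant bundle and of metrized bundles $Q'$ with $[2]^*Q'\cong Q'^{\,2^w}$ for some $w\ge1$. Write the metric of $Q'$ as $e^f$ times the canonical one. Then $f\circ[2]-2^wf$ is constant. As $f$ is bounded, it is constant.

For (b), first let the $\Vcal_i$ be finitely generated. They define a model of $Y+g$. For the associated formal metrics, $\langle s_0,\dots,s_p\rangle$ has norm at most $1$. Equality holds if the $s_i$ have no common zero on the special fibre, and this is true for general $s$. Passing to the canonical metrics multiplies the norm by $\exp E_{Y+g}(u_{\Vcal_0},\dots,u_{\Vcal_p})$. Finally, for any bounded $\Vcal$ and any $c\in K$ with $0<|c|<1$, there is a finitely generated module between $c\Vcal$ and $\Vcal$. We conclude by letting $|c|\to1$.
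\end{proof}

\begin{cor}\label{Eprops}
Fix $u=(u_0,\dots,u_p)$ as in \ref{energy}. For effective $Y$, the function $g\mapsto E_{Y+g}(u)$ is continuous, and
\begin{itemize}
\item[(a)] $E_Y(u)\le E_{Y+\gamma_\rho}(u)\le E_{Y+\xi_0}(u)$;
\item[(b)] it is Lipschitz on $\Sigma$ with constant $C\deg Y$;
\item[(c)] $\bigl(E_{Y+\gamma_\rho}(u)-E_Y(u)\bigr)/\deg Y\to0$ as $\rho\to0$, uniformly in $Y$.
\end{itemize}
\end{cor}

\begin{proof}
Continuity, (a) and (b) follow from Proposition \ref{res} and Lemma \ref{neron} by uniform approximation, because $\deg(Z\ominus Y)\le C\deg Z\deg Y$. The $\omega_i$ are translation invariant, so $E_{Y+g}(u)$ is the local height of $Y$ for the functions $u_i(\,\cdot+g)$. The function $u_i(x+g)-u_i(x)$ is continuous on $(A\times A)^\an$ and vanishes for $g=0$. By compactness, it is uniformly small on $\Aan\times G_\rho$ for small $\rho$. This gives (c).
\end{proof}

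It follows from \ref{energy} that $g\mapsto\int_{Y+g}\eta$ is continuous for every test form $\eta$.

\begin{lem}\label{smooth}
For every smooth $(p,p)$-form on $\Aan$, there is a test form with the same integrals over all $p$-cycles, also after extension of $K$.
\end{lem}

\begin{proof}
By a partition of unity, the question is local. Locally, the form is the pull-back of a superform on a bounded open subset of $\R^r$ under $(-\log|s_i/s_0|)_i$, and we may assume that $s_0,\dots,s_r$ generate a line bundle on $A_K$.

The restriction of $d'x_I\wedge d''x_J$ to a $p$-plane is given by a product of two Pl\"ucker coordinates. These products span an irreducible ${\rm GL}_r$-module, so they are linear combinations of squares of decomposable $p$-covectors. On $p$-dimensional polyhedra, we may therefore replace the superform by a sum of terms $f\bigwedge_{i=1}^pd'd''\psi_i$, where each $\psi_i$ is the square of a linear form.

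Cut off $\psi_i$ outside the bounded set. For large $m$, both $m\log(1+\sum e^{-x_j})$ and its sum with $\psi_i$ are convex. They define semipositive toric metrics on ${\mathscr O}_{{\mathbb P}^r}(m)$ which are smooth on the torus. Over the torus, their Monge--Amp\`ere measures are the products of their Chern forms \cite[\S\S5--6]{CLD}. Pulling back these metrics proves the claim.
\end{proof}

\section{Fourier coefficients on the skeleton}\label{fourier}

\begin{art}\label{formula}
We recall the description of canonical measures due to Gubler \cite[Thm.~6.7]{Gu2}, in the polystable form of Gubler and Stadl\"oder \cite{GS}. A $d$-dimensional subvariety $X$ of $A_K$ has a strictly polystable alteration $\phi:X'\to X$. A stratum $S$ of dimension $e$ of the special fibre corresponds to a face $\Delta_S$ of dimension $j=d-e$ of the skeleton. Let $\lambda_S$ be its Lebesgue measure, normalized by its lattice. The map $\val\circ\phi$ is affine on $\Delta_S$ and sends the exterior product of a lattice basis to an element $\tau_S\in\bigwedge^jN_\R$. The closure of $S$ maps to $\tilde B$ by a morphism which is canonical up to translation. Let $z_S\in N_e(\tilde B)$ be the push-forward of its fundamental class. Then
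\begin{equation}\label{GS}
c_1(\phi^*\overline M)^d=\sum_S\frac{d!}{e!}\;b_M(\tau_S,\tau_S)\,(\Hcal_M^e\cdot z_S)\,\lambda_S ,
\end{equation}
where $b_M$ is extended to $\bigwedge^jN_\R$ by Gram determinants. The references treat ample $M$. Both sides are polynomial in $M$, so the formula holds for all $M$.

A product of two such alterations is again one, and its strata and faces are products. We use it when we apply \eqref{GS} to a product in $A\times A$.
\end{art}

\begin{definition}
Let $H=\bigoplus_j(\bigwedge^jN_\R)^{\otimes2}\otimes N_{p-j}(\tilde B)$. Let $\chi$ be a character of $\Sigma$, viewed as a function on $\Aan$. For every $p$-dimensional subvariety $Y$ of $A_K$, we fix an alteration $\phi$ and put
\[
T_Y(\chi)=\frac1{\deg\phi}\sum_S\Bigl(\int_{\Delta_S}\chi\circ\phi\;d\lambda_S\Bigr)\,\tau_S\otimes\tau_S\otimes z_S\in H_\C .
\]
We extend this linearly to cycles.
\end{definition}

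The space $H$ has finite dimension and the classes $z_S$ are effective. Hence \eqref{GS} for $M=L$ gives
\begin{equation}\label{Tbound}
\|T_Y(\chi)\|\le C\deg Y\qquad\text{for effective }Y.
\end{equation}
Let $P=m^*L\otimes p_1^*L^{-1}\otimes p_2^*L^{-1}$ on $A\times A$, where $m$ is the addition. Define $\Pcal$ on $\tilde B\times\tilde B$ in the same way from $\Hcal_L$. We equip $N_e(\tilde B)$ with the form $(-1)^e\,\Pcal^{2e}\cdot(z\times z')/(2e)!$ and $\bigwedge^jN_\R$ with $b_L$. This gives a symmetric bilinear form $(\ ,\ )$ on $H$ for which the summands are orthogonal.

\begin{lem}\label{hodge}
The form $(\ ,\ )$ is positive definite, and every $p$-cycle $Y$ satisfies
\begin{equation}\label{square}
\int_{Y\times Y}\chi(x)\overline{\chi(y)}\;c_1(\overline P)^{2p}=(-1)^p(2p)!\,\bigl(T_Y(\chi),\overline{T_Y(\chi)}\bigr).
\end{equation}
\end{lem}

\begin{proof}
We have $b_P((x,y),(x',y'))=b_L(x,y')+b_L(y,x')$. Its Gram determinant on $\Delta_S\times\Delta_{S'}$ vanishes unless both faces have the same dimension $j$. In that case, it equals $(-1)^jb_L(\tau_S,\tau_{S'})^2$. Now \eqref{square} follows from \eqref{GS}.

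It remains to prove positivity on $N_e(\tilde B)$. By Lieberman's theorem \cite{Kl}, the Lefschetz components of an algebraic class on $\tilde B$ are algebraic. In the exterior algebra of $H^1$, the Lefschetz summands of a given degree are distinct irreducible modules for the symplectic group. Our form is invariant under this group. So the summands are orthogonal, and on each of them the form is a universal rational multiple of the Hodge--Riemann form. These multiples are positive. Indeed, on a complex abelian variety with orthonormal coordinates $w_i$, our form is a positive multiple of $\sum_{I,J}|\int_zdw_I\wedge d\bar w_J|^2$. The claim is therefore the Hodge standard conjecture for $\tilde B$, that is, positivity of the Hodge--Riemann form on primitive algebraic classes. It holds by \cite{Mi} and \cite{OAI}.
\end{proof}

\begin{prop}\label{linear}
For every test form $\eta$ and every $\chi$, there is a linear form $l$ on $H_\C$ such that all $p$-cycles $Y$ satisfy
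\[
\int_\Sigma\overline{\chi(g)}\Bigl(\int_{Y+g}\eta\Bigr)d\mu(g)=l\bigl(T_Y(\chi)\bigr).
\]
\end{prop}

\begin{proof}
We have to show that the left hand side respects every linear relation among finitely many vectors $T_Y(\chi)$. This property passes to limits. So we fix finitely many subvarieties $Y$ and assume $\eta=f\theta_1\wedge\dots\wedge\theta_p$ with Fubini--Study data. Put $\pi(w,y)=w-y$. After multiplication by $\deg A$, the left hand side is
\[
\int_{A\times Y}\overline{\chi(w)}\chi(y)f(w)\;p_1^*(\theta_1\wedge\dots\wedge\theta_p)\wedge c_1(\pi^*\overline L)^n .
\]
This is Fubini's formula for $\pi$. For formal data, it is the projection formula, and it extends by uniform approximation because the fibre integrals are continuous.

By \ref{general}, there is a complete intersection $W$ of dimension $n-p$ such that, for each of our $Y$, this integral is as close as we like to
\[
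\int_{W\times Y}\overline{\chi(w)}\chi(y)f(w)\;c_1(\pi^*\overline L)^n .
\]
We evaluate this by \eqref{GS}. Let $S$ be a stratum for $W$ and $S'$ a stratum for $Y$. The contribution of $S\times S'$ depends on $S'$ through the product of three factors: the integral of $\chi$ over $\Delta_{S'}$, a Gram determinant which is linear in $\tau_{S'}\otimes\tau_{S'}$, and an intersection number which is linear in $z_{S'}$. The sum is thus a linear function of $T_Y(\chi)$.
\end{proof}

\begin{prop}\label{canonical}
The functional $\langle\omega_{[Y]},\eta\rangle=\int_\Sigma\bigl(\int_{Y+g}\eta\bigr)d\mu(g)$ depends only on the numerical class of $Y$. For $\alpha=c_1(L_1)\cdots c_1(L_{n-p})$, we have $\omega_\alpha=c_1(\overline L_1)\wedge\dots\wedge c_1(\overline L_{n-p})$.
\end{prop}

\begin{proof}
If $Y$ is numerically trivial, then $T_Y(1)=0$ by Lemma \ref{hodge}. So the first claim follows from Proposition \ref{linear}.

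For the second, we may assume that the $L_i$ are ample and symmetric. Approximate the canonical metric of $L_i$ by the $m$-th root of a Fubini--Study metric on $L_i^m$, with curvature $\theta_i$. General complete intersections for these linear systems have class $m^{n-p}\alpha$. By \ref{general} and Fubini's formula, we obtain
\[
\deg(A)\,\langle\omega_\alpha,\eta\rangle=\int_{A\times A}\eta(y+g)\wedge(\theta_1\wedge\dots\wedge\theta_{n-p})(y)\wedge c_1(\overline L)^n(g).
\]
In the limit, we may replace $\theta_i$ by $c_1(\overline L_i)$. The integral over $y$ is then independent of $g$ by translation invariance.
\end{proof}

\begin{rem}
Positivity in Lemma \ref{hodge} is classical for $p=1$, where it is positivity of the Rosati involution. For $\dim B\le4$, it is known by work of Ancona \cite{An}. If $A_K$ has good reduction, then $\chi=1$ is the only character, and $T_Y(1)$ is the specialization of $[Y]$. In this case, we do not need Lemma \ref{hodge}, because numerical and homological equivalence agree on $A_K$ \cite{Kl}.
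\end{rem}

\begin{art}\label{measures}
By the Bogomolov conjecture \cite{Zh2}, a small strict sequence is \emph{generic}: a proper closed subset contains only finitely many of its members \cite[\S3]{BI}. For a small generic sequence in an abelian variety, the measures $c_1(\overline L)^p\wedge\delta_{Y_k}/\deg Y_k$ converge to the Haar probability measure at every archimedean place \cite{BI,Au}. At a finite place, they converge to $\mu$ \cite[\S3]{Yu}.
\end{art}

\begin{prop}\label{vanish}
If $(Y_k)$ is small and strict and $\chi\ne1$, then $T_{Y_k}(\chi)=o(\deg Y_k)$.
\end{prop}

\begin{proof}
Let $Y_k^\sigma$ be the geometric components of $Y_k$. We first show that the proportion of pairs with $Y_k^\sigma\times Y_k^\tau$ contained in a fixed hypersurface $V\subset A\times A$ tends to zero. We may assume that $V$ has an equation $\sum_ia_i(x)b_i(y)=0$, where the sections $a_i$ are linearly independent and $b_1\ne0$. For large $k$, choose $y\in Y_k^\tau$ with $b_1(y)\ne0$. If $Y_k^\sigma\times Y_k^\tau\subset V$, then $Y_k^\sigma$ lies in the divisor of $\sum b_i(y)a_i$. Over $\C$, the divisors of the linear system spanned by the $a_i$ form a compact family of Haar null sets. By \ref{measures}, the proportion of components $Y_k^\sigma$ in such a divisor tends to zero, uniformly in the family. This proves the assertion.

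Let $M$ be ample and symmetric on $A\times A$. By Zhang's inequalities \cite[Thm.~1.10]{Zh1}, the normalized $M$-heights of all components of $Y_k\times Y_k$ tend to zero uniformly. The function $\chi(x)\overline{\chi(y)}$ has mean zero on $\Sigma\times\Sigma$. We apply \ref{measures} to $A\times A$, which has only countably many closed subsets over $F$. For each $\ve>0$, we obtain a hypersurface $V$ such that this function has average at most $\ve$ in absolute value on every $2p$-dimensional subvariety of sufficiently small height which is not contained in $V$. Hence
\[
\int_{Y_k\times Y_k}\chi(x)\overline{\chi(y)}\;c_1(\overline M)^{2p}=o\bigl((\deg Y_k)^2\bigr).
\]
By polynomial interpolation, $c_1(\overline P)^{2p}$ is a linear combination of finitely many such $c_1(\overline M)^{2p}$. We conclude by Lemma \ref{hodge}.
\end{proof}

\section{From an archimedean place to a finite place}\label{global}

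For a graded linear series $R$ of $L$, we denote by $R|_Y$ its restriction to $Y$. We use the notion of a series \emph{containing an ample series} from \cite{BC,LM}.

\begin{lem}\label{position}
There is a constant $C$, depending only on $A$, $L$ and $p$, with the following property. Let $F'/F$ be finite, let $(Y_k)$ be small and strict over $F'$, and let $R$ be a graded linear series of $L$ over $F'$ containing an ample series. Then
\[
\limsup_{k\to\infty}\Bigl(1-\frac{\vol(R|_{Y_k})}{\deg Y_k}\Bigr)\le C\,\bigl(\deg A-\vol(R)\bigr).
\]
\end{lem}

\begin{proof}
We embed $F'$ in $\C$. Let $\omega$ be the invariant K\"ahler form in $c_1(L)$. After passing to a subsequence, $\delta_{Y_k}/\deg Y_k$ converges to a closed strongly positive current $S$. By \ref{measures}, its trace $S\wedge\omega^p$ is the Haar measure. The trace of a positive current dominates its coefficients, so these are bounded functions. Since $\omega^{n-p}$ is interior to the strongly positive cone, the closed current $T=C\omega^{n-p}-S$ is strongly positive for a constant $C$ as in the statement.

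For large and divisible $m$, the space $R_m$ defines a map $\psi$ which is birational onto its image. On a resolution $\pi:A'\to A$ of its base ideal, we have $\pi^*L=M+D$ with $M=\frac1m\psi^*{\mathscr O}(1)$ and $D$ effective. The numbers $M^n$ tend to $\vol(R)$ by \cite[Thm.~3.5]{LM}. Let $\beta$ be a smooth semipositive form on $A'$ in the class of $M$. We view $\beta^p$ as a form on $A$ with integrable coefficients.

We claim that $\int_A(\omega^p-\beta^p)\wedge T\ge0$. By convolution and dominated convergence, we may assume $T$ smooth. Then the integral equals
\[
\sum_{i=0}^{p-1}\int_D\pi^*\omega^i\wedge\beta^{p-1-i}\wedge\pi^*T ,
\]
which is non-negative. Since $M$ and $L$ are nef, it follows that
\[
1-\int_A\beta^p\wedge S\le C\bigl(L^n-M^p\cdot\pi^*L^{n-p}\bigr)\le C(L^n-M^n).
\]
For large $k$, the variety $Y_k$ meets the open set where $\psi$ is an embedding and $\pi$ is an isomorphism. Hence $\vol(R|_{Y_k})\ge\int_{Y_k}\beta^p$. Inserting cut-off functions supported outside the base locus, we see that $\liminf\int_{Y_k}\beta^p/\deg Y_k\ge\int_A\beta^p\wedge S$. We conclude by letting $m\to\infty$.
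\end{proof}

\begin{thm}\label{transfer}
There is a constant $C$, depending only on $A$, $L$ and $p$, such that
\[
\liminf_{k\to\infty}\frac{E_{Y_k}(u)}{\deg Y_k}\ge C\,E_A(u)
\]
for every small strict sequence $(Y_k)$ and every $L$-psh function $u\le0$ on $\Aan$.
\end{thm}

\begin{proof}
By uniform approximation, we may assume that $u$ is defined by finitely many sections over a finite extension $F'\subset K$ of $F$. We replace $Y_k$ by a component over $F'$ for which $E(u)/\deg$ is minimal. The new sequence is small and strict. Let $\kappa>0$ be the weight of the place $F'\subset K$ in the absolute height.

Choose $c>0$ with $u+c\ge0$. Let $\overline N$ be obtained from $\overline L$ by multiplying the metric at this place by $e^{-u-c}$. Then $\overline N$ is nef, and torsion points have $\overline N$-height at most $t_0=\kappa c$.

Let $X$ be $A$ or $Y_k$, and let $d=\dim X$. Let $R^t_X$ be the graded series spanned in degree $m$ by the sections of $L^m|_X$ whose supremum norm for $\overline N$ is at most $1$ at the finite places and at most $e^{-tm}$ at the infinite places. The arithmetic volume of a nef adelic line bundle is its top self-intersection \cite{Zh1,Mo}. The formula for the arithmetic volume in \cite[\S\S1--2]{BC} therefore gives
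\begin{equation}\label{BC}
\int_0^\infty\vol(R^t_X)\,dt=\frac{\overline N^{d+1}\cdot X}{d+1}=(\hat h(X)+t_0)\deg X+\frac{\kappa\,E_X(u)}{d+1}.
\end{equation}
Torsion points are dense, so $R^t=R^t_A$ vanishes in positive degrees for $t>t_0$. Moreover $R^t|_{Y_k}\subset R^t_{Y_k}$. We deduce
\begin{align*}
-\frac{\kappa E_A(u)}{n+1}&=\int_0^{t_0}\bigl(\deg A-\vol(R^t)\bigr)\,dt,\\
-\frac{\kappa E_{Y_k}(u)}{(p+1)\deg Y_k}&\le\hat h(Y_k)+\int_0^{t_0}\Bigl(1-\frac{\vol(R^t|_{Y_k})}{\deg Y_k}\Bigr)dt .
\end{align*}
Except for one value of $t$, the series $R^t$ either contains an ample series or vanishes in positive degrees \cite[\S1]{BC}. In the latter case, the inequality of Lemma \ref{position} holds once $C\deg A\ge1$. The last integrand lies in $[0,1]$, so Fatou's lemma compares the two integrals. The weight $\kappa$ cancels, and the resulting constant is independent of $F'$ and $u$.
\end{proof}

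\section{Truncated intersection numbers}\label{tubes}

\begin{art}
Let $Y$ and $Z$ be effective cycles on $A_K$ of dimensions $p$ and $n-p-1$. Then $Z\ominus Y$ is an effective divisor, and we define
\begin{equation}\label{irho}
i_\rho(Y,Z)=\varphi_{Z\ominus Y}(\xi_0)-\varphi_{Z\ominus Y}(\gamma_\rho)\ge0 .
\end{equation}
In the case of good reduction, $\varphi_{Z\ominus Y}(\xi_0)-\varphi_{Z\ominus Y}(a)$ is the intersection number of the closures of $Y+a$ and $Z$ in the abelian scheme. So we recover the definition in the introduction.
\end{art}

The next lemma says that a generic small translate stays away from $Z$, uniformly in $Y$.

\begin{lem}\label{distance}
There is an open neighbourhood $U$ of $Z^\an$ in $\Aan$ such that, for every $p$-dimensional subvariety $Y$, no point of $(Y+\gamma_\rho)^\an$ maps to $U$.
\end{lem}

\begin{proof}
The addition $Z\times A\to A$ is isomorphic to a projection. It is flat, so its analytification is open \cite[Thm.~9.2.3]{Du}. Let $U$ be the image of $Z^\an\times G_\rho^-$.

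If the claim fails, then $y+g=z+h$ over some complete extension of $K$, with $y\in Y$, $z\in Z$, $h\in G^-_\rho$ and $g$ lying over $\gamma_\rho$. The coordinates of $g-h$ and $g$ differ by less than $\rho$. Hence $g-h=z-y$ also lies over $\gamma_\rho$. This is impossible, because $\gamma_\rho$ is Zariski dense in $A_K$ and $\dim Z+\dim Y<n$.
\end{proof}

\begin{art}
A bounded function $u$ on $\Aan$ defines norms $\|s\|_{mu}=\sup\|s\|e^{-mu}$ on $H^0(L^m)$. Put
\[
\vol(u)=\lim_{m\to\infty}\frac{(n+1)!}{m^{n+1}}\log\frac{\det\metr_{0}}{\det\metr_{mu}} .
\]
The limit exists by \cite{CM} and \cite[\S9]{BE}. If $u$ is $L$-psh, then $\vol(u)=E_A(u)$ \cite[Thm.~A]{BE}.
\end{art}

\begin{lem}\label{monotone}
If continuous functions $u_j$ increase to a bounded function $u$, then $\vol(u_j)\to\vol(u)$.
\end{lem}

\begin{proof}
We use the construction of the volume in \cite{CM}. Fix local coordinates $z$ at a $K$-point and a monomial order. Let $c_u(m,\nu)$ be the supremum of $-\log\|s\|_{mu}$ over the sections $s\in H^0(L^m)$ with leading term $z^\nu$. This function is superadditive. Let $\hat c_u$ be the least concave function on the interior of the Okounkov body with $\hat c_u(\nu/m)\ge c_u(m,\nu)/m$. Then $\hat c_u-\hat c_0$ is bounded by $\sup|u|$, and $\vol(u)=(n+1)!\int(\hat c_u-\hat c_0)$.

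By compactness of $\Aan$, we have $\|s\|_{mu}=\inf_j\|s\|_{mu_j}$. Hence $c_u=\sup_jc_{u_j}$. An increasing limit of concave functions is concave, so $\hat c_u=\sup_j\hat c_{u_j}$. The claim follows by monotone convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{trunc}]
We may assume that $Z$ is integral, with ideal sheaf $I$. Choose $m_0$ and generators $t_i$ of $I\otimes L^{m_0}$ with $\|t_i\|\le1$. Let $U$ be as in Lemma \ref{distance}. Choose $r\ge1$ with $\max_i\log\|t_i\|\ge1-r$ on the compact set $\Aan\setminus U$.

Fix an integer $\ell\ge m_0+3$ and let $j$ run through the powers of $2$. Let $\Vcal_j$ be the unit ball of $V_j=H^0(I^j\otimes L^{j\ell})$ for the canonical supremum norm. Put
\[
w_j=\frac1{j\ell}\,u_{\Vcal_j},\qquad u_j=\max(w_j,-r/\ell).
\]
The $u_j$ form an increasing sequence of $L$-psh functions with values in $[-r/\ell,0]$.

We first show that, for large $j$ and all effective $p$-cycles $Y$,
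\begin{equation}\label{gain}
i_\rho(Y,Z)\le-\ell^{p+1}E_Y(u_j).
\end{equation}
The module $\Vcal_j$ contains $t_i^js$ for every section $s$ of $L^{j(\ell-m_0)}$ of norm at most $1$. The canonical metric is semipositive, so the supremum of $\log\|s\|$ over these $s$ is $o(j)$ uniformly on $\Aan$. For large $j$, we thus have $w_j\ge-r/\ell$ outside $U$. By Lemma \ref{distance}, $u_j=w_j$ on $Y+\gamma_\rho$.

Let $s\in\Vcal_j^{p+1}$. If the divisors of $s$ meet properly, then their intersection contains $Z$ with multiplicity at least $j^{p+1}$. By Proposition \ref{res}(a), the section $\Res_Y(s)$ then vanishes along $j^{p+1}(Z\ominus Y)$. Such tuples are Zariski dense, as the base locus of $V_j$ is $Z$. So this vanishing holds for all $s$. Applying Lemma \ref{neron} to the residual divisor, we get
\[
\log\|\Res_Y(s)(\gamma_\rho)\|\le\log\|\Res_Y(s)(\xi_0)\|-j^{p+1}i_\rho(Y,Z).
\]
The first term on the right is at most $0$, by Proposition \ref{res}(b) for the unit ball of $H^0(L^{j\ell})$. We take the supremum over $s$ and use Proposition \ref{res}(b) again. This gives
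\[
(j\ell)^{p+1}E_{Y+\gamma_\rho}(u_j)\le-j^{p+1}i_\rho(Y,Z).
\]
Now \eqref{gain} follows from Corollary \ref{Eprops}(a).

Next, we show that
\begin{equation}\label{cost}
\lim_jE_A(u_j)\ge-C_Z\,r\,\ell^{-p-2}
\end{equation}
with $C_Z$ independent of $\ell$. Let $u=\sup u_j$ and $m=j\ell$. On $H^0(L^m)$, we have $\metr_0\le\metr_{mu}\le e^{mr/\ell}\metr_0$. Since $u\ge w_j$, the two norms agree on $V_j$. The logarithm of the ratio of their determinants is therefore at most $(mr/\ell)\,{\rm codim}\,V_j$ in absolute value.

Let $D$ be the exceptional divisor of the blow-up of $I$. Then $\ell L-D$ is ample, and
\[
{\rm codim}\,V_j=\bigl(\ell^nL^n-(\ell L-D)^n\bigr)\frac{j^n}{n!}+o(j^n).
\]
We have $L^{n-i}D^i=0$ for $1\le i\le p$, because $\dim Z=n-p-1$. So the bracket is $O(\ell^{n-p-1})$. This gives $\vol(u)\ge-C_Z\,r\,\ell^{-p-2}$, and \eqref{cost} follows from Lemma \ref{monotone}.

We combine \eqref{gain}, Theorem \ref{transfer} and \eqref{cost}, letting first $k$ and then $j$ tend to infinity. The result is
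\[
\limsup_{k\to\infty}\frac{i_\rho(Y_k,Z)}{\deg Y_k}\le\frac{C\,C_Z\,r}{\ell}.
\]
The numerator is independent of $\ell$, and we let $\ell\to\infty$.
\end{proof}

\section{Equidistribution}\label{proofs}

\begin{proof}[Proof of Theorem \ref{main}]
Let $u_i=u_{\Vcal_i}$ be Fubini--Study functions for very ample symmetric line bundles $M_0,\dots,M_p$. For effective $Y$ and $s\in\prod\Vcal_i$, put
\[
e_Y(g)=\frac{E_{Y+g}(u_0,\dots,u_p)}{\deg Y},\qquad
r_{Y,s}(g)=\frac{\log\|\Res_Y(s)(g)\|}{\deg Y}\le e_Y(g).
\]
We only consider tuples $s$ whose divisors meet properly. A bar denotes the mean over $\Sigma$. By \ref{energy} and Proposition \ref{canonical}, it is enough to prove $e_{Y_k}(0)-\bar e_{Y_k}\to0$.

By Proposition \ref{linear}, each Fourier coefficient of $e_Y|_\Sigma$ is a linear function of $T_Y(\chi)/\deg Y$. The same holds for $r_{Y,s}$. Indeed, by Proposition \ref{res}(b), it is the decreasing limit of the functions $e_Y$ for the modules $K^\circ s_i+c\Vcal_i$ as $c\to0$. Proposition \ref{vanish} shows that the non-trivial Fourier coefficients of $e_{Y_k}$ and $r_{Y_k,s}$ tend to zero. These functions are uniformly Lipschitz on $\Sigma$ by Corollary \ref{Eprops}(b) and Lemma \ref{neron}. The Arzel\`a--Ascoli theorem gives
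\begin{equation}\label{flat}
e_{Y_k}(\xi_0)=\bar e_{Y_k}+o(1),\qquad r_{Y_k,s}(\xi_0)=\bar r_{Y_k,s}+o(1).
\end{equation}
Together with Corollary \ref{Eprops}(a), this proves $e_{Y_k}(0)\le\bar e_{Y_k}+o(1)$.

For the converse, let $\ve>0$. Choose finitely many subvarieties $X$ whose vectors $T_X(1)$ form a basis of the span of all $T_Y(1)$. By Proposition \ref{res}(b), a general $s$ satisfies $r_{X,s}=e_X$ on a given finite subset of $\Sigma$. If this subset is sufficiently dense, then the Lipschitz bounds give $0\le\bar e_X-\bar r_{X,s}\le\ve$ for all these $X$. The difference $\bar e_Y-\bar r_{Y,s}$ is a linear function of $T_Y(1)/\deg Y$, and this vector is bounded by \eqref{Tbound}. Hence
\begin{equation}\label{mean}
\bar e_Y-\bar r_{Y,s}\le C\ve\qquad\text{for all effective }Y,
\end{equation}
with $C$ independent of $\ve$.

We fix this $s$ and let $Z$ be the intersection of its divisors. By Corollary \ref{Eprops}(c), there is $\rho$ with $e_Y(0)\ge e_Y(\gamma_\rho)-\ve$ for all $Y$. We obtain
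\begin{align*}
e_{Y_k}(0)&\ge r_{Y_k,s}(\gamma_\rho)-\ve
= r_{Y_k,s}(\xi_0)-\frac{i_\rho(Y_k,Z)}{\deg Y_k}-\ve\\
&\ge\bar e_{Y_k}-(C+1)\ve-o(1),
\end{align*}
where the last step uses Theorem \ref{trunc}, \eqref{flat} and \eqref{mean}. Since $\ve$ was arbitrary, the proof is complete.
\end{proof}

\begin{proof}[Proof of Corollary \ref{heights}]
By multilinearity, we may assume that the $M_i$ are ample with semipositive metrics. The height of $Y_k$ is the sum of its height for the canonical metrics and of weighted local heights $E_{Y_k}$ at finitely many places. The canonical term lies between $0$ and $C\,\hat h(Y_k)\deg Y_k$. At finite places, the normalized local heights converge by Theorem \ref{main}.

At an archimedean place, let $\chi\ne1$ be a character of $A(\C)$. In orthonormal coordinates $w_i$, the left hand side of \eqref{square} is a non-zero constant times $\sum_{I,J}|\int_Y\chi\,dw_I\wedge d\bar w_J|^2$. The proof of Proposition \ref{vanish} shows that this is $o((\deg Y_k)^2)$ for $Y=Y_k$. So every limit of $\delta_{Y_k}/\deg Y_k$ is translation invariant, and hence determined by $\alpha$. This gives convergence of the local heights for smooth metrics. The general case follows by uniform approximation.
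\end{proof}

\begin{ex}
Theorem \ref{main} is false over function fields, so the archimedean place in Section \ref{global} plays an essential role. Let $A_0$ be an abelian variety of dimension $n\ge2$ over $\C$, and let $I$ be the ideal of the origin. Fix a large $\ell$. Let $Y_k$ be the intersection of $n-1$ general divisors of $I^k\otimes L^{k\ell}$. This curve has degree $(k\ell)^{n-1}\deg A_0$ and multiplicity $k^{n-1}$ at the origin. After base change to $\C(t)$, we get a strict sequence of height zero.

At any place, let $u=\max(\log|z_1|,\dots,\log|z_n|,-1)$ on the formal fibre of the origin, where the $z_i$ are local parameters, and let $u=0$ elsewhere. Then $\eta=u\,d'd''u$ is a test form, and $\int_{Y_k}\eta=-k^{n-1}$. On the other hand, $Y_k+\xi_0$ misses this formal fibre, so $\langle\omega_{[Y_k]},\eta\rangle=0$.
\end{ex}

\end{document}
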